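\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\rd}{{\rm d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\M}{\mathsf{M}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dGamma}{\mathrm{d}\Gamma}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\Hatom}{H_{\mathrm{atom}}}
\newcommand{\Hdas}{\H_{\mathrm{das}}}
\newcommand{\Oion}{\Omega^{\mathrm{ion}}_+}
\newcommand{\sprod}[2]{\langle #1,#2\rangle}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\Ran}{\operatorname{Ran}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Op}{\operatorname{Op}}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}
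\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}
\title{\bf Asymptotic Completeness above the Ionization Threshold\\
for an Atom with a Dynamical Nucleus}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An electron and a nucleus, both non-relativistic, spinless and free to move,
interact through the Coulomb potential and are coupled to the quantized
radiation field, with an ultraviolet cutoff and an infrared cutoff $\sigma>0$.
We prove \emph{asymptotic completeness} at the energies at which both particles
are slower than light. For hydrogen these reach up to $(1-2\alpha)m_ec^2/2$,
far \emph{above the ionization threshold}. Every state decomposes, for large
times, into free photons accompanied either by a bound dressed atom or by a
dressed electron and a dressed nucleus that recede from each other along Coulomb
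asymptotes. Thus Rayleigh scattering, photoionization, radiative recombination,
bremsstrahlung and Compton scattering are described by one unitary scattering
matrix.

The coupling is assumed to be weak. For a scalar field the required smallness
does not depend on $\sigma$. For minimal coupling to the Maxwell field we need
$\alpha\log(1/\sigma)$ to be small. The number of photons is not restricted, and
no Fermi Golden Rule condition is used. The infrared cutoff is not removed.
\end{abstract}

\section{Introduction}

Asymptotic completeness has been established for several models of
non-relativistic matter coupled to a quantized field. Derezi\'nski and G\'erard
\cite{DG2} proved it for confined particles and massive bosons. For photons with
an infrared cutoff, Fr\"ohlich, Griesemer and Schlein proved it for an atom with
a static nucleus \cite{FGS2}, for one free electron \cite{FGS3}, and for an atom
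with a dynamical nucleus \cite{FGS4}. In \cite{FGS2} and \cite{FGS4} the total
energy lies below the ionization threshold. Without infrared cutoff, there are
conditional results for bound electrons \cite{Ge,FS} and an unconditional one
for the weakly coupled spin-boson model \cite{DGK}. One free particle coupled to
massive bosons is treated, below the two-boson threshold, in \cite{DM}.

In each of these theorems the matter forms a \emph{single cluster}, and only
bosons can leave it. Less is known when the matter itself can break up.
Asymptotic photon fields exist above the ionization threshold \cite{FGS1}, the
probability of photoionization has been computed to leading order
\cite{BKZ,GZ}, and scattering states with two massive fragments have been
constructed \cite{DP1,DP2}. To our knowledge, it has not been shown that such
states are complete. Three problems arise that have no counterpart below the
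threshold.
\begin{enumerate}
\item[i)] A photon that leaves one fragment need not escape. It may hit the
other fragment, be sent back, and so on, deflecting the fragments each time.
\item[ii)] Each fragment must be shown to build up its own photon cloud. Dressed
particles do not have a quadratic dispersion law, so the Galilean structure used
in $N$-body scattering theory is lost.
\item[iii)] The force between the fragments has long range, and infinitely many
bound states accumulate at the threshold. At fixed coupling they cannot all be
treated by perturbation theory.
\end{enumerate}

In this paper we solve these problems for the system studied in \cite{FGS4}, and
also for its version with minimal coupling to the Maxwell field. The electron
($j=1$) and the nucleus ($j=2$) have positions $x_j$, momenta $p_j$ and masses
$m_j$. In units with $\hbar=c=1$, the Hamiltonian is
\[
H_g=\sum_{j=1,2}\Big(\frac{(p_j+gA_j(x_j))^2}{2m_j}+gA^0_j(x_j)\Big)
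+V(x_1-x_2)+H_f .
\]
Here $H_f$ is the field energy, and $A_j$, $A_j^0$ are field operators whose
form factors are supported in $\sigma\le|k|\le\Lambda$. The potential $V$ may be
an attractive or a repulsive Coulomb potential. We consider total energies below
a number $\Sigma>0$ at which neither particle reaches the speed of light. For
hydrogen, $\Sigma$ can be about $250$\,keV, while the binding energy is
$13.6$\,eV.

There are two kinds of final states of the matter. The first kind forms the
space $\Hdas$ of wave packets of \emph{dressed atom states}, that is, of
eigenvectors of $H_g$ at fixed total momentum. The second kind describes the
\emph{ionized atom}. Let $E_j(p_j)$ be the energy of the dressed particle $j$,
and let $J$ attach the two photon clouds to a two-particle wave function $f$. We
construct
\[
\Oion f=\lim_{t\to\infty}e^{iH_gt}\,J\,U_D(t)f ,
\]
where $U_D(t)$ is the evolution generated by $E_1(p_1)+E_2(p_2)$, corrected by
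Dollard's phase \cite{Do}. Our \emph{main result}, Theorem \ref{thm:AC}, says
that the vectors
\[
a_+^*(h_1)\cdots a_+^*(h_n)\,(\gamma+\Oion f),\qquad \gamma\in\Hdas,\quad n\ge0,
\]
with total energy below $\Sigma$ span $\Ran\one(H_g<\Sigma)$. Here $a_+^*(h)$
creates an outgoing photon. The same holds for $t\to-\infty$, so the scattering
matrix is unitary. The bound of one third of the speed of light and the Golden
Rule hypothesis, both imposed in \cite{FGS4}, are not needed.

The proof classifies the states $\psi$ that have no outgoing photons. We first
show that, in such a state, all photons eventually stay within a distance of
order $1+|x_1-x_2|$ from the particles. If $\psi\perp\Hdas$, the RAGE theorem
then forces the particles apart in the time mean. This step needs no information
about the bound states. Next, each particle is shown to relax locally to its
dressed state, whatever the distant photons do. The central step is a virial
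argument. We construct an observable whose derivative has no singular
contribution from the emission or absorption of photons. On dressed particles
this derivative is $-1/t$ times
\[
\sum_{j}\big(P_j-(\nabla E_j)^{-1}(x_j/t)\big)\cdot\big(\nabla E_j(P_j)-x_j/t\big)
+\sum_{\text{distant photons}}\big(|k|-k\cdot y/t\big),
\]
as long as the photon positions $y$ are well inside the light cone. Both sums
are non-negative, the first because $E_j$ is convex. Hence both vanish in the
time mean. This excludes photons that bounce between the fragments, and it shows
that the fragments are outgoing. An argument in the manner of Enss \cite{E}
concludes the proof.

The localization in Fock space and the reduction to asymptotic vacua go back to
\cite{DG2}. The particle part of our observable is modelled on the one used in
$N$-body theory \cite{Gr,DG1}. Its photon part interpolates between the dilation
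multiplier and Morawetz's conformal multiplier for the wave equation. The proof
uses $\sigma>0$ in an essential way, and we do not treat more than two
particles.

Section \ref{sec:model} defines the model and collects basic bounds. Section
\ref{sec:spec} studies a single dressed particle. In Section \ref{sec:wave} we
construct the wave operators and state the main theorem, which is proved in
Sections \ref{sec:vac}--\ref{sec:AC}. Two appendices contain formulas on Fock
space and the proof of a maximal velocity estimate.

\section{The Model}\label{sec:model}

Let $\F$ be the bosonic Fock space over $\h=L^2(\R^3;\C^\ell)$, with vacuum
$\Omega$, number operator $N$, energy $H_f=\dGamma(|k|)$ and momentum
$P_f=\dGamma(k)$. The position of a photon is $y=i\nabla_k$, and
$\hat k=k/|k|$. The Hilbert space is $\H=L^2(\R^6)\otimes\F$. We put
$x=x_1-x_2$, $\phi(h)=a(h)+a^*(h)$, $\phi_j(h)=\phi(e^{-ik\cdot x_j}h)$, and
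\begin{equation}\label{eq:H}
H_g=\sum_{j=1,2}\Big(\frac{m_j}{2}v_j^2+g\phi_j(\kappa_j^0)\Big)+V(x)+H_f,
\qquad m_jv_j=p_j+g\phi_j(\kappa_j),
\end{equation}
where $g\ge0$ and $\kappa_j=(\kappa_j^1,\kappa_j^2,\kappa_j^3)$. This operator
commutes with the total momentum $\Pi=p_1+p_2+P_f$. We write
$\Hatom=\sum_jp_j^2/2m_j+V(x)$.

\begin{quote}
{\bf Hypothesis (H0):} $V\in C^\infty(\R^3\setminus\{0\})$ is real. For
$|x|\le1$ we have $|V(x)|+|x||\nabla V(x)|\le C/|x|$. For some $\mu\in(1/2,1)$
and $|x|\ge1$ we have $|\partial^\alpha V(x)|\le C_\alpha|x|^{-\mu-|\alpha|}$.

{\bf Hypothesis (H1):} The form factors $\kappa_j^a\in C_0^\infty(\R^3;\C^\ell)$,
$a=0,\dots,3$, are supported in $S=\{\sigma\le|k|\le\Lambda\}$, where
$\sigma>0$, and $k\cdot\kappa_j(k)=0$.

{\bf Hypothesis (H2):} $\Sigma>0$, and there are $\Sigma_4>\Sigma$ and $\beta<1$
such that, for $j=1,2$,
\[
\big\||p_j|\,\one(\Hatom\le\Sigma_4)\big\|<m_j\beta
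\qquad\text{and}\qquad \Sigma_4<m_j\beta^2/2 .
\]
\end{quote}
We fix $\Sigma<\Sigma_1<\Sigma_2<\Sigma_3<\Sigma_4$ and
$\beta<\beta_1<\beta_2<\beta_3<1$. The strength of the coupling is measured by
\[
\lambda=g\max_{j,a}\|\nabla\kappa_j^a\|_{L^2}.
\]
By Hardy's inequality, $g\||k|^s\kappa^a_j\|\le2\Lambda^{s+1}\lambda$ for
$s\ge-1$. From now on (H0)--(H2) are assumed, and $\lambda$ is small. How small
it must be will not depend on $\sigma$, nor will the constants in bounds of the
form $C\lambda$. Other constants may depend on $\sigma$.

\medskip
\emph{Remarks.}
\begin{itemize}
\item[1)] Let $V=-\alpha/|x|$ with $0<\alpha<1/2$, and let $m_2\ge m_1$. From
$p_1^2/2m_1-1/|x|\ge-m_1/2$ we get
$\Hatom+\alpha m_1/2\ge(1-\alpha)p_1^2/2m_1+p_2^2/2m_2$. So (H2) holds whenever
$0<\Sigma<(1-2\alpha)m_1/2$. The smallness condition on $\lambda$ can be kept
fixed as $\alpha$ decreases.
\item[2)] The model of \cite{FGS4} has $\ell=1$ and $\kappa_j=0$. If
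$\kappa_j^0=\tilde\kappa_j(k)\chi(|k|/\sigma)$, with $\tilde\kappa_j\in
C_0^\infty$ and a smooth step function $\chi$, then $\lambda\le Cg$ uniformly in
$\sigma$.
\item[3)] For the Maxwell field in the Coulomb gauge take $\ell=3$,
$\kappa_j^0=0$ and $\kappa_j^a=\tilde\kappa_j(k)\chi(|k|/\sigma)|k|^{-1/2}
(e_a-\hat k_a\hat k)$. The longitudinal modes are free and can be discarded at
the end. Here $g^2$ is the fine structure constant, and
$\lambda^2\le Cg^2\log(2\Lambda/\sigma)$.
\end{itemize}

Photons with $k\notin S$ do not interact. Let $\H_i\subset\H$ be the invariant
subspace of states that contain no such photons. Then $\H\simeq\H_i\otimes\F_s$,
where $\F_s$ is the Fock space of the modes outside $S$, and the second factor
evolves freely. So it suffices to study $H_g$ on $\H_i$. Following
\cite{FGS2,FGS4}, we choose a smooth function $\omega(k)\ge|k|$ with
$\omega(k)=|k|$ for $|k|\ge\sigma/4$ and $\omega_0=\inf\omega>0$. We denote by
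$H$ the operator \eqref{eq:H} with $H_f$ replaced by $\dGamma(\omega)$. It
agrees with $H_g$ on $\H_i$. We write $\psi_t=e^{-iHt}\psi$.

Let $H_0=\Hatom+\dGamma(\omega)$. The usual bounds on creation and annihilation
operators give
\begin{equation}\label{eq:rel}
\|(H-H_0)(H_0+i)^{-1}\|\le C\lambda .
\end{equation}
Hence $H$ is self-adjoint on $D(H_0)$, and $N$ is $H$-bounded. The same argument
shows that $H_g$ is self-adjoint.

\begin{lemma}\label{lm:basic}
\begin{itemize}
\item[i)] $\|v_j\ph\|\le\beta\|\ph\|$ for $\ph\in\Ran\one(H\le\Sigma_3)$, where
$\|v_j\ph\|^2=\sum_a\|v_j^a\ph\|^2$.
\item[ii)] $(H+i)N^n\one(H\le E)$ is bounded for all $n$ and $E$.
\item[iii)] Let $f\in C_0^\infty((-\infty,\Sigma_2))$ and $\beta'>\beta$. For
all unit vectors $u$, all $a,s\in\R$ and all $d\ge\max(1,\beta'|s|)$,
\[
\|\one(u\cdot x_j\ge a+d)\,e^{-iHs}f(H)\,\one(u\cdot x_j\le a)\|\le C_nd^{-n}.
\]
\end{itemize}
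\end{lemma}

\begin{proof}
i) Take $f\in C_0^\infty((-\infty,\Sigma_4))$ with $0\le f\le1$ and $f=1$ on the
spectrum of $H$ below $\Sigma_3$. By \eqref{eq:rel} and the Helffer--Sj\"ostrand
formula, $\|(H_0+i)(f(H)-f(H_0))\|\le C\lambda$. Since
$f(H_0)=\one(\Hatom\le\Sigma_4)f(H_0)$, the claim follows from (H2).

ii) Conjugation by $e^{isN}$ multiplies the form factors by $e^{is}$. So all
iterated commutators of $H$ with $N$ are $H$-bounded, and
$(H+i)N^n(H+i)^{-1}(N+1)^{-n}$ is bounded. As $N$ is $H$-bounded, the claim
follows by induction on $n$.

Part iii) is proved in Appendix \ref{app:mv}.
\end{proof}

Let $\chi(x_1,x_2)$ be bounded with bounded gradient, and let $p=(p_1,p_2)$.
Integration by parts and part ii) give
\begin{equation}\label{eq:interp}
\|\chi N^np^\alpha\psi_t\|^2\le C\|\one_{\supp\chi}\psi_t\|,\qquad|\alpha|\le1,
\end{equation}
for $\psi$ of bounded energy. We call $\psi$ \emph{localized} if
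$\psi=f(H)\ph$, where $f$ is as in iii) and $\ph\in\H_i$ vanishes for large
$|x_1|+|x_2|$. Covering the exterior of a ball by finitely many half-spaces, we
obtain, for localized $\psi$,
\begin{equation}\label{eq:cone}
\|\one(|x_j|\ge\beta_1|t|)N^np^\alpha\psi_t\|=O(|t|^{-\infty}),
\qquad|\alpha|\le1 .
\end{equation}
By density, the left side tends to zero for every $\psi$ in
\[
\H_\Sigma=\H_i\cap\Ran\one(H<\Sigma).
\]
Finally, we regard $(a\ph)(k)=a(k)\ph$ as an element of $\h\otimes\H$. Then
$\|a\ph\|=\|N^{1/2}\ph\|$ and
$\sprod{\ph}{\dGamma(b)\ph}=\sprod{a\ph}{b\,a\ph}$.

\section{The Spectrum of the One-Particle Hamiltonians}\label{sec:spec}

The particle $j$ alone is described by
$H_j=m_jv_j^2/2+g\phi_j(\kappa_j^0)+\dGamma(\omega)$ on $L^2(\R^3)\otimes\F$.
Conjugation by $e^{iP_f\cdot x_j}$ turns $H_j$ into the direct integral of
\[
H_j(P)=\frac{m_j}2v_j^2+g\phi(\kappa_j^0)+\dGamma(\omega),\qquad
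m_jv_j=P-P_f+g\phi(\kappa_j),
\]
and it turns $y-x_j$ into $y$. Let $E_j(P)=\inf\sigma(H_j(P))$. With
$b_0=(k\cdot y+y\cdot k)/2$ and $\Re A=(A+A^*)/2$, we define the translation
invariant operator
\begin{equation}\label{eq:Y}
Y_j=\Re\,v_j\cdot\big(p_j-g\phi_j(ib_0\kappa_j)\big)-g\phi_j(ib_0\kappa_j^0).
\end{equation}
Results of the following kind go back to \cite{F}; see also \cite{FGS3,P,FP}. We
give a proof because we need them for both couplings and uniformly in $\sigma$.
The index $j$ is omitted in the proposition and its proof.

\begin{prop}\label{prop:one}
We have $E\ge-C\lambda$, and $\{E\le\Sigma_1\}$ is a compact subset of
$\{P^2/2m<\Sigma_2\}$. On the ball $P^2/2m\le\Sigma_3$ the following holds.
\begin{itemize}
\item[i)] $E(P)$ is a simple isolated eigenvalue. Its normalized eigenvector
$\psi(P)$, with $\sprod{\Omega}{\psi(P)}>0$, contains only photons with
$k\in S$. The maps $P\mapsto E(P)$, $e^N\psi(P)$ and
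$\jap y^2e^{N/2}a\psi(P)$ are smooth.
\item[ii)] Every eigenvector of $H(P)$ in $\Ran\Gamma(\one(|k|\ge\sigma/2))$
with eigenvalue at most $\Sigma_4$ is a multiple of $\psi(P)$.
\item[iii)] $E(P)-P^2/2m$ and its derivatives of first and second order are
$O(\lambda)$.
\item[iv)] In the state $\psi(P)$, the expectation of $v$ is $\nabla E(P)$ and
the expectation of $Y+H_f$ is $P\cdot\nabla E(P)$.
\end{itemize}
\end{prop}

\begin{proof}
The bound \eqref{eq:rel} and Lemma \ref{lm:basic} ii) hold for $H(P)$, with the
same proofs. For $g=0$ the infimum of the spectrum is $P^2/2m$ if $|P|\le m$,
and it is at least $m/2$ otherwise. This gives the first sentence, and
$E=P^2/2m+O(\lambda)$ on the ball. Moreover,
\begin{equation}\label{eq:v2}
\frac m2v^2\le H(P)+C\lambda^2,\qquad H(P+q)=H(P)+q\cdot v+\frac{q^2}{2m}.
\end{equation}
So $\|v\ph\|\le\beta$ for unit vectors with mean energy at most $\Sigma_4$, and
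$\min(E,\Sigma_4)$ is Lipschitz with constant $\beta$. For $P$ in the ball it
follows that
\begin{equation}\label{eq:lip}
E(P-k)\ge E(P)-\beta|k|\qquad\text{for all }k .
\end{equation}

i) Suppose that the spectral subspace of $H(P)$ below $E(P)+(1-\beta)\omega_0/2$
contains unit vectors $\ph_n\rightharpoonup0$. Let $T:\F\to\F\otimes\F$ be the
isometry of Appendix \ref{app:fock} for a smooth partition $(c(y/R),s(y/R))$,
where $c$ has compact support and equals one near the origin. Up to $O(1/R)$,
$\sprod{\ph_n}{H(P)\ph_n}$ equals the expectation in $T\ph_n$ of the operator
that acts as $H(P-\sum k_i)+\sum\omega(k_i)$ when the second factor contains
photons $k_1,k_2,\dots$. By compactness, $\Gamma(c(y/R))\ph_n\to0$. So in the
limit the second factor contains at least one photon. By \eqref{eq:lip}, the
expectation is then at least $E(P)+(1-\beta)\omega_0$. This is a contradiction
for large $R$. Hence $E(P)$ is a discrete eigenvalue.

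An eigenvector $\ph$ with eigenvalue $E'$ satisfies the pull-through formula
\begin{equation}\label{eq:pull}
\big(H(P-k)+\omega(k)-E'\big)a(k)\ph=-G(k)\ph,\qquad
G(k)=g\big(\kappa^0(k)+\kappa(k)\cdot v\big).
\end{equation}
Put $R_k=(H(P-k)+\omega(k)-E(P))^{-1}$. By \eqref{eq:v2} and \eqref{eq:lip},
\begin{equation}\label{eq:Rk}
\|R_k\|+\|R_kv\|\le C/|k|\qquad(|k|\le\Lambda),
\end{equation}
with $C$ independent of $\sigma$. So a normalized ground state $\psi$ has
photons only in $S$, and $\|N^{1/2}\psi\|\le C\lambda$. Two orthonormal vectors
cannot both be this close to $\C\Omega$, so $E(P)$ is simple. By analytic
perturbation theory, $E(P)$ and $\psi(P)$ are smooth.

Let $F=2\min(N,n)$. Conjugation by $e^F$ multiplies each creation or
annihilation operator by a function of $N$ bounded by $e^2$. So the conjugated
interaction still obeys \eqref{eq:rel}, and
\[
0=\Re\sprod{e^F\psi}{e^F(H(P)-E)\psi}\ge\sprod{e^F\psi}{(\omega_0N/2-C)e^F\psi}.
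\]
Letting $n\to\infty$ we see that $\|e^{2N}\psi(P)\|$ is bounded. By
interpolation with the $C^l$ norms, every $P$-derivative of the $n$-photon
component of $\psi(P)$ is $O(e^{-3n/2})$. Finally,
$a(k)\psi(P)=-R_kG(k)\psi(P)$ is smooth in $(k,P)$ and compactly supported in
$k$. So $\jap y^4a\psi(P)$ is smooth, and the Schwarz inequality completes the
proof of i).

ii) Let $\eta(k)$ be a smooth vector field that is bounded together with its
derivatives, and let $b=(\eta\cdot y+y\cdot\eta)/2$. Conjugation by
$\Gamma(e^{isb})$ moves $k$ along the flow of $\eta$ and replaces $\kappa$ by
$e^{isb}\kappa$. If $\ph$ is an eigenvector, then $N^n\ph\in D(H(P))$ for all
$n$, so the conjugated operator applied to $\ph$ is differentiable in $s$. This
justifies the virial identity
\begin{equation}\label{eq:vir}
\big\langle\ph,\big[\dGamma(\eta\cdot\nabla\omega)
-\Re\,v\cdot\big(\dGamma(\eta)+g\phi(ib\kappa)\big)
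-g\phi(ib\kappa^0)\big]\ph\big\rangle=0 .
\end{equation}
Let $\ph$ be a unit eigenvector as in ii), let $n=\|a\ph\|$, and take
$\eta=\hat k$ for $|k|\ge\sigma/4$. Pairing \eqref{eq:pull} with $a(k)\ph$ and
using \eqref{eq:v2}, we get $\|(v-k/m)a\ph\|\le\beta n+C\lambda$. Since
$a(k)v=(v-k/m)a(k)+g\kappa(k)/m$, the identity \eqref{eq:vir} yields
$n^2\le\beta n^2+C\lambda(1+n)$. Hence $n^2\le C\lambda$. So $\ph$ cannot be
orthogonal to $\psi(P)$, which proves ii).

iv) The first statement is the Feynman--Hellmann formula. The second is
\eqref{eq:vir} for $\ph=\psi(P)$ and $\eta(k)=k$ on $S$, because $p=P-P_f$.

iii) By iv), $\nabla E=P/m+O(\lambda)$. Fix $P$, and change the phase so that
$u_a=\partial_a\psi$ is orthogonal to $\psi$ at this point. Let
$U=\sum_a\|u_a\|$ and $\Delta=v-\nabla E(P)$. Then $(H(P)-E)u_a=-\Delta^a\psi$.
For $k\in S$, the operator $R_k(H(P)-E)=1-R_k(|k|-k\cdot v+k^2/2m)$ is uniformly
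bounded by \eqref{eq:Rk}. Therefore
\[
\|R_k\Delta\psi\|\le CU,\qquad
R_k\psi=\frac{\psi+R_k\,k\cdot\Delta\psi}{|k|-k\cdot\nabla E+k^2/2m}.
\]
With $\rho(k)=g\sum_{a=0}^3|\kappa^a(k)|$, it follows that
$a(k)\psi=c_k\psi+r_k$, where $|c_k|\le C\rho(k)/|k|$ and
$\|r_k\|\le C\rho(k)U$. Differentiating \eqref{eq:pull} with respect to $P_a$
gives
\[
a(k)u_a=-R_k\Big(G(k)u_a+\frac gm\kappa^a(k)\psi
+\Big(\Delta^a-\frac{k_a}m\Big)(c_k\psi+r_k)\Big).
\]
Hence $\|a(k)u_a\|\le C\rho(k)|k|^{-1}(1+U)$, and
$\|N^{1/2}u_a\|\le C\lambda(1+U)$. Since $u_a\perp\psi$, we also have
$|\sprod{\Omega}{u_a}|\le C\lambda\|u_a\|$. So $U\le C\lambda$, and
$\partial_a\partial_bE=\delta_{ab}/m+2\Re\sprod{u_a}{v^b\psi}
=\delta_{ab}/m+O(\lambda)$.
\end{proof}

Let $B_j=\{P^2/2m_j<\Sigma_2\}$ and $B=B_1\times B_2$. We shall use $E_j$ only
on $B_j$. Outside $B_j$ we redefine it by smoothly cutting off
$E_j(P)-P^2/2m_j$. By iii), the new function $E_j$ is smooth and uniformly
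convex on $\R^3$.

\section{Scattering Theory}

We discuss $t\to+\infty$. The limit $t\to-\infty$ is treated in the same way.

\subsection{The Wave Operators}\label{sec:wave}

The energy and the relative velocity of two dressed particles are
\[
\eps(p)=E_1(p_1)+E_2(p_2),\qquad\nu(p)=\nabla E_1(p_1)-\nabla E_2(p_2).
\]
The set $\cO=\{\eps<\Sigma\}$ is relatively compact in $B$, and $\nu\ne0$ almost
everywhere. We write $L^2(\cO)\subset L^2(B)\subset L^2(\R^6)$ for the spaces of
functions with momenta in these sets. The operator
$J_j=e^{-iP_f\cdot x_j}\psi_j(p_j)$ is an isometry from $L^2(B_j)$ into
$L^2(\R^3)\otimes\F$, and $H_jJ_j=J_jE_j(p_j)$. We put
\[
\J=J_1\otimes J_2,\qquad J=I\J ,
\]
where $I:\F\otimes\F\to\F$ is the scattering identification of Appendix
\ref{app:fock}. By Proposition \ref{prop:one} i), $J\theta(p)$ is bounded for
$\theta\in C_0^\infty(B)$. Let $V_\infty$ be a smooth function that equals $V$
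for $|x|\ge1$, and let
\[
\chi_R=\one(|x|\ge2R)\;\Gamma\big(\one(|y-x_1|\le R/2)\big)\otimes
\Gamma\big(\one(|y-x_2|\le R/2)\big).
\]

\begin{lemma}\label{lm:cook}
Let $\theta\in C_0^\infty(B)$. Then
$\big(HJ\theta-J\theta\,(\eps(p)+V_\infty(x))\big)\jap x^{1+\mu}$ is bounded.
Moreover, with $N$ the total photon number on $\F\otimes\F$,
\begin{equation}\label{eq:clouds}
\|2^{N/2}(1-\chi_R)\J\theta f\|\le CR^{-2}\|f\|+C_R\|\jap x^{-1}f\| .
\end{equation}
\end{lemma}

\begin{proof}
Up to a unitary operator that commutes with $x_1$ and $x_2$, $\J\theta$ is a
vector-valued Fourier multiplier. It has compact support and is smooth in the
norms of Proposition \ref{prop:one} i). So powers of $\jap x$ can be moved
through it. This gives \eqref{eq:clouds}. It also shows that
$(V-V_\infty)J\theta\jap x^2$ and $[V_\infty,J\theta]\jap x^{1+\mu}$ are
bounded.

By \eqref{eq:I}, $HI-I(H_1+H_2+V)$ is $I$ times a finite sum of terms. Each term
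contains an operator $a(e^{-ik\cdot x_1}h)$ acting on the second Fock space, or
an operator $a(e^{-ik\cdot x_2}h)$ acting on the first, with $h\in C_0^\infty$.
The remaining factor is bounded by $C(N+1)$ on the vectors in question. Now use
$\jap x^2\le C\jap{y-x_1}^2\jap{y-x_2}^2$. One weight is absorbed by the form
factor, and the other by the photon cloud. So each term, applied to
$\J\theta\jap x^2$, is bounded.
\end{proof}

The Dollard evolution is
\[
U_D(t)=\exp\Big(-it\eps(p)-i\int_0^tV_\infty(s\nu(p))\,\rd s\Big).
\]
We call $\theta\in C_0^\infty(\cO)$ \emph{elementary}, with direction $u$ and
speed $c>0$, if $\eps$ agrees near $\supp\theta$ with a function $\tilde\eps$ of
the following kind. It is the sum of an affine function and a real
$C_0^\infty$ function, and $\tilde\nu=(\nabla_1-\nabla_2)\tilde\eps$ satisfies
$u\cdot\tilde\nu\ge4c$ on all of $\R^6$. Here $u$ is a unit vector. Every
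$\theta$ supported close enough to a point with $\nu\neq0$ is elementary, as one
sees by cutting off the remainder in the first order Taylor formula for $\eps$.

\begin{prop}[The ionized channel]\label{prop:ion}
The limit $\Oion f=\lim_{t\to\infty}e^{iHt}JU_D(t)f$ exists for
$f\in L^2(\cO)$. It defines an isometry into $\H_\Sigma$ that intertwines
$(\eps(p),p_1+p_2)$ with $(H,\Pi)$. If $\psi\perp\Ran\Oion$ and $\theta$ is
elementary, then
\begin{equation}\label{eq:enss}
\lim_{t\to\infty}\ \sup_{\|f\|\le1}
\big|\sprod{\psi_t}{J\theta(p)\,\one(u\cdot x\ge3ct)f}\big|=0 .
\end{equation}
\end{prop}

\begin{proof}
Let $\theta$ be elementary. Define $\tilde U_D$ like $U_D$, with $\tilde\eps$ in
place of $\eps$, so that $\theta\tilde U_D=U_D\theta$. Let $W(s,x)$ be
$V_\infty(x)$ times a smooth function of $x/s$ that vanishes near zero and
equals one for $|x|\ge cs$. Then $W(s,s\tilde\nu)=V_\infty(s\tilde\nu)$. The
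functions $s^\mu W(s,s\,\cdot)$, $s\ge1$, are bounded together with all
derivatives. So the semiclassical calculus \cite{Z}, with parameter $1/s$, gives
\begin{equation}\label{eq:dollard}
\|(W(s,x)-V_\infty(s\tilde\nu(p)))f\|\le
Cs^{-1-\mu}\big(\|(x-s\tilde\nu(p))f\|+\|f\|\big).
\end{equation}
Let $U(s,t)$ be the propagator of $\tilde\eps(p)+W(s,x)$. The Heisenberg
derivative of $x-s\tilde\nu(p)$ is $O(s^{-\mu})$ in norm, both for $U$ and for
$\tilde U_D$. So along either evolution, with Schwartz initial data,
\eqref{eq:dollard} is $O(s^{-2\mu})$, which is integrable. In particular,
$\tilde U_D(s)^*U(s,t)$ converges strongly as $s\to\infty$.

For $\hat f\in C_0^\infty$, non-stationary phase in the relative momentum gives
$\|\one(|x|\le cs)\tilde U_D(s)f\|=O(s^{-\infty})$. By Lemma \ref{lm:cook} and
\eqref{eq:dollard}, the derivative of $e^{iHs}J\theta\tilde U_D(s)f$ is then
integrable. The vectors $\theta f$ span a dense subspace of $L^2(\cO)$, so
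$\Oion$ exists. It is isometric by \eqref{eq:clouds}, because $I$ is isometric
on $\Ran\chi_R$. The intertwining relations follow from translation invariance
and from the strong convergence $U_D(t+\tau)U_D(t)^*\to e^{-i\tau\eps}$.

Put $Z_t=\one(u\cdot x\ge3ct)$. We claim that
\begin{equation}\label{eq:out}
\|\one(u\cdot x\le2cs)U(s,t)Z_t\|\le C_ns^{-n},\qquad s\ge t\ge1 .
\end{equation}
The $C_0^\infty$ part of $\tilde\eps(p)$ is a convolution with a Schwartz
function. Cut this kernel off at distance $s^{1/2}$. This changes $U(s,t)$ by
$O(s^{-\infty})$. Now conjugate the generator by $e^{-\gamma u\cdot x}$, with
$\gamma=s^{-1/2}$. Its imaginary part becomes
$-\gamma u\cdot\tilde\nu+O(\gamma^2)\le-3c\gamma$ for large $s$. So for the
truncated evolution the norm in \eqref{eq:out} is at most
$\exp(2c\gamma s-3c\gamma(s-t)-3c\gamma t)=\exp(-cs^{1/2})$. This proves
\eqref{eq:out}.

Let $\|f\|\le1$ and $\ph(s)=J\theta\,U(s,t)Z_tf$. By Lemma \ref{lm:cook} and
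\eqref{eq:out}, $\|(H-i\partial_s)\ph(s)\|\le Cs^{-1-\mu}$. Hence
\[
\sprod{\psi_t}{J\theta Z_tf}=\lim_{s\to\infty}\sprod{\psi_s}{\ph(s)}+O(t^{-\mu})
=\sprod{\psi}{\Oion\theta f_+}+O(t^{-\mu}),
\]
where $f_+=\lim_s\tilde U_D(s)^*U(s,t)Z_tf$. The first term on the right
vanishes.
\end{proof}

Next we construct the asymptotic fields by Cook's method, as in \cite{FGS1}. Let
$h_t=e^{-i\omega t}h$. For $h\in C_0^\infty(\{|k|>\sigma/4\})$, the functions
$(h_t,e^{-ik\cdot x_j}\kappa_j^a)$ are bounded, and they are $O(t^{-\infty})$ for
$|x_j|\le\beta_1t$. By \eqref{eq:cone}, the limits
\[
a_+^\sharp(h)\psi=\lim_{t\to\infty}e^{iHt}a^\sharp(h_t)\psi_t
\]
exist for localized $\psi$. Since $N$ is $H$-bounded, they exist for all
$\psi\in\H_\Sigma$ and all $h\in\h_i=L^2(S;\C^\ell)$. They satisfy the canonical
commutation relations as forms on $\H_\Sigma$. They also satisfy
$e^{-iH\tau}a_+^\sharp(h)=a_+^\sharp(h_\tau)e^{-iH\tau}$, so they shift the
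energy by the frequencies in $\supp h$. For the modes outside $S$ we put
$a_+^\sharp(h)=a^\sharp(h)$. The space of \emph{asymptotic vacua} is
\[
\K=\{\psi\in\H_\Sigma:\ a_+(h)\psi=0\text{ for all }h\in\h_i\}.
\]
It is closed and invariant under $H$ and $\Pi$.

Decompose $\H_\Sigma$ into a direct integral over the total momentum $\Pi$. We
define $\Hdas\subset\H_\Sigma$ as the direct integral of the pure point
subspaces of the fibers of $H$. It includes any excited states that fail to
decay.

\begin{lemma}\label{lm:sub}
$\Hdas$ and $\Ran\Oion$ are mutually orthogonal subspaces of $\K$.
\end{lemma}

\begin{proof}
For $\psi$ in either space,
$\limsup_{t\to\infty}\|\one(\min_j|y-x_j|>R)\,a\psi_t\|\to0$ as $R\to\infty$.
For $\Hdas$ this holds because the orbit is precompact in each fiber. For
$\Ran\Oion$ it follows from Proposition \ref{prop:one} i). If
$h\in C_0^\infty(\{|k|>\sigma/4\})$, then $h_t$ tends to zero uniformly in
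position space. So $a(h_t)\psi_t\to0$, and $\psi\in\K$. Finally,
$\|\one(|x|>R)\psi_t\|$ is small uniformly in $t$ if $\psi\in\Hdas$ and $R$ is
large, whereas $\one(|x|\le R)\psi_t\to0$ if $\psi\in\Ran\Oion$. This gives the
orthogonality.
\end{proof}

On the space $(\Hdas\oplus L^2(\cO))\otimes\F$ we define the asymptotic
Hamiltonian $H_{\rm as}=(H_g\oplus\eps(p))\otimes1+1\otimes H_f$ and the wave
operator
\begin{equation}\label{eq:Omega}
\Omega_+\big((\gamma,f)\otimes a^*(h_1)\cdots a^*(h_n)\Omega\big)
=a_+^*(h_1)\cdots a_+^*(h_n)\,(\gamma+\Oion f).
\end{equation}
Here the maximal energy of $(\gamma,f)$ plus the maximal frequencies of the
$h_l$ must be less than $\Sigma$. By the commutation relations and Lemma
\ref{lm:sub}, $\Omega_+$ extends to an isometry on $\Ran\one(H_{\rm as}<\Sigma)$
that intertwines $H_{\rm as}$ with $H_g$.

\begin{theorem}[Asymptotic Completeness]\label{thm:AC}
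Assume Hypotheses (H0)--(H2). There is $\lambda_0>0$, depending only on
$m_1,m_2,V,\Lambda$ and $\Sigma$, such that for $\lambda\le\lambda_0$
\begin{equation}\label{eq:K}
\K=\Hdas\oplus\Ran\Oion ,
\end{equation}
and $\Omega_\pm$ are unitary from $\Ran\one(H_{\rm as}<\Sigma)$ onto
$\Ran\one(H_g<\Sigma)$. In particular, the scattering matrix
$\Omega_+^*\Omega_-$ is unitary.
\end{theorem}

In Sections \ref{sec:vac}--\ref{sec:obs} we fix a unit vector $\psi\in\K$ that
is orthogonal to $\Hdas$, and we put $\xi_t=a\psi_t$.

\subsection{The Photons in an Asymptotic Vacuum}\label{sec:vac}

Choose $\delta>0$ with $1-2\delta>\beta_3$, and put $C_0=4/\delta$. Choose
finitely many unit vectors $n_i$ and real functions
$\vartheta_i\in C_0^\infty(\{|k|>\sigma/4\})$ such that
$|\hat k-n_i|\le\delta$ on $\supp\vartheta_i$, and such that
$\vartheta=\sum_i\vartheta_i$ equals one near $S$. Then
$\vartheta(k)\xi_t=\xi_t$.

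\begin{lemma}\label{lm:far}
\begin{itemize}
\item[i)] $\displaystyle\lim_{R\to\infty}\limsup_{t\to\infty}
\|\one(|y-x_1|\ge C_0|x|+R)\,\xi_t\|=0$.
\item[ii)] $\displaystyle\lim_{t\to\infty}
\|\one(n_i\cdot y\ge\beta_2t)\,\vartheta_i(k)\,\xi_t\|=0$ for every $i$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\h\otimes\H$ let $K=\omega+H$. Then $aH=Ka+G_1+G_2$, where
$G_j=ge^{-ik\cdot x_j}(\kappa_j^0+\kappa_j\cdot v_j)$. The operator
$\jap{y-x_j}^2G_j(H+i)^{-1}$ is bounded. With $G=G_1+G_2$, we have
\begin{equation}\label{eq:duh}
\xi_t=e^{iKs}\xi_{t+s}+i\int_0^se^{iKr}G\psi_{t+r}\,\rd r .
\end{equation}
Let $u$ be a unit vector with $|u\cdot n_i|\ge1-\delta$, and let $Z_R$ be the
characteristic function of the set where $u\cdot(y-x_j)\ge R$ for both $j$. We
shall prove that
\begin{equation}\label{eq:Z}
\limsup_{t\to\infty}\|Z_R\,\vartheta_i(k)\,\xi_t\|\le C/R .
\end{equation}

\emph{Step 1.} Let $f_0\in C_0^\infty((-\infty,\Sigma_1))$ satisfy
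$f_0(H)\psi=\psi$. Let $f\in C_0^\infty((-\infty,\Sigma_2))$ be real and equal
to one on the spectrum of $H$ below $\Sigma_1$. Then $(1-f(H))f_0(K)=0$. By the
Helffer--Sj\"ostrand formula, $\xi_t-f_0(K)\xi_t$ is an integral of the vectors
$(K-z)^{-1}G_j(H-z)^{-1}\psi_t$. The commutator of $y-x_j$ with $K$ is
$K$-bounded, and its commutators with $\vartheta_i(k)$ and $f(H)$ are bounded.
Hence
\[
\|Z_R\,\vartheta_i(k)(1-f(H))\xi_t\|\le C/R .
\]

\emph{Step 2.} Suppose that $u\cdot n_i>0$, so that $u\cdot\nabla\omega>\beta_3$
on $\supp\vartheta_i$. We claim that, for $s\ge0$, $a\in\R$ and large $d$,
\begin{equation}\label{eq:escape}
\big\|\one\big(u\cdot(y-x_j)\le a-d+(\beta_2-\beta_1)s\big)\,
e^{-iKs}f(H)\vartheta_i(k)\,\one\big(u\cdot(y-x_j)\ge a\big)\big\|
\le\frac{C}{(d+s)^2}.
\end{equation}
To see this, cut space into slabs of unit width in $u\cdot x_j$. By Lemma
\ref{lm:basic} iii) and Schur's test, $e^{-iHs}f(H)$ differs by
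$O((d+s)^{-\infty})$ from an operator that increases $u\cdot x_j$ by at most
$\beta_1s+d/3$. By non-stationary phase, $e^{-i\omega s}\vartheta_i$ differs by
$O((d+s)^{-\infty})$ from an operator that increases $u\cdot y$ by at least
$\beta_2s-d/3$. This proves \eqref{eq:escape}. Taking $a=R$ and $d=R/2$, we get
\begin{equation}\label{eq:miss}
\|Z_R\,\vartheta_i(k)f(H)e^{iKs}\jap{y-x_j}^{-2}\|\le C(R+|s|)^{-2}
\end{equation}
for $s\ge0$. If $u\cdot n_i<0$, the same argument gives \eqref{eq:miss} for
$s\le0$.

\emph{Step 3.} Apply $Z_R\vartheta_if(H)$ to \eqref{eq:duh}. If $u\cdot n_i>0$,
let $s\to\infty$. The integral is $O(1/R)$ by \eqref{eq:miss}. The first term
tends to zero weakly, because
$\sprod{h\otimes\ph}{e^{iKs}\xi_{t+s}}\to\sprod{\ph}{a_+(h)\psi_t}=0$. If
$u\cdot n_i<0$, take $s=-t$. The integral is again $O(1/R)$. The first term is
$Z_R\vartheta_if(H)e^{-iKt}\xi_0$. It tends to zero as $t\to\infty$, by
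\eqref{eq:escape} for the direction $-u$ and by approximating $\xi_0$ with
vectors of compact support. Together with Step 1, this proves \eqref{eq:Z}.

\emph{Step 4.} For a unit vector $e$, choose the sign so that
$\pm n_i\cdot e\ge0$, and let $u$ be the unit vector in the direction of
$\pm n_i+\delta e$. Then $|u\cdot n_i|\ge1-\delta$ and $u\cdot e\ge\delta/2$.
Suppose that the direction of $y-x_1$ lies within $\delta/4$ of $e$, and that
$|y-x_1|\ge C_0|x|+R$. Then $u\cdot(y-x_j)\ge\delta R/4$ for both $j$. Finitely
many vectors $e$ cover all directions, so \eqref{eq:Z} implies i). For ii), take
$u=n_i$ in \eqref{eq:Z} and use that
$\|\one(|x_j|\ge\beta_1t)\xi_t\|\to0$.
\end{proof}

Fix a free ultrafilter on $\mathbb N$. For bounded measurable functions $F(t)$
we define the mean
\[
\M[F]=\lim_n\frac1{\log n}\int_1^nF(t)\,\frac{\rd t}t ,
\]
the limit being taken along the ultrafilter. The mean is linear, positive and
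invariant under shifts of $t$. It vanishes if the Ces\`aro means of $F$ tend to
zero. It also vanishes on $tF'(t)$ if both $F$ and $tF'$ are bounded.

\begin{lemma}\label{lm:rage}
$\M[\|\one(|x|\le\rho)\psi_t\|^2]=0$ for every $\rho$.
\end{lemma}

\begin{proof}
Let $\Gamma_R=\Gamma(\one(|y-x_1|\le C_0\rho+R))$. The operator
$\one(|x|\le\rho)\Gamma_R\one(H\le\Sigma)$ commutes with $\Pi$. By Rellich's
theorem it is compact in every fiber, since the energy bounds $p_2^2$, $N$ and
$\dGamma(\omega)$. In almost every fiber, $\psi$ lies in the continuous
subspace. The RAGE theorem and dominated convergence give
$\M[\|\one(|x|\le\rho)\Gamma_R\psi_t\|^2]=0$. On the other hand,
\[
\|\one(|x|\le\rho)(1-\Gamma_R)\psi_t\|\le\|\one(|y-x_1|\ge C_0|x|+R)\,\xi_t\| .
\]
Now let $R\to\infty$ and use Lemma \ref{lm:far} i).
\end{proof}

By (H0), Hardy's inequality and \eqref{eq:interp}, the lemma implies
\begin{equation}\label{eq:Vzero}
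\M\big[\|V\psi_t\|^2\big]=\M\big[\|x\cdot\nabla V\psi_t\|^2\big]=0 .
\end{equation}

\subsection{Relaxation to Dressed Particles}\label{sec:relax}

Let $c$ and $s$ be smooth real functions on $\R^3$ with $c^2+s^2=1$, $c=1$ on
$|y|\le1/2$ and $s=1$ on $|y|\ge1$. For $R\ge1$ put
\[
c_1=c\Big(\frac{y-x_1}R\Big),\quad
c_2=s\Big(\frac{y-x_1}R\Big)c\Big(\frac{y-x_2}R\Big),\quad
c_3=s\Big(\frac{y-x_1}R\Big)s\Big(\frac{y-x_2}R\Big).
\]
Let $T:\H\to L^2(\R^6)\otimes\F\otimes\F\otimes\F$ be the associated isometry of
Appendix \ref{app:fock}. On the target space, the operators $v_j$, $Y_j$, $H_j$
and $J_j$ refer to the $j$-th Fock factor. We put
$\tilde H=H_1+H_2+\dGamma_3(\omega)$, and $\tilde\Pi$ denotes the total
momentum. Then $T\Pi=\tilde\Pi T$. For bounded families of vectors or numbers
that depend on $R$ and $t$, we write
\[
X\approx X'\qquad\text{if}\qquad\lim_{R\to\infty}\M\big[\|X-X'\|^2\big]=0 .
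\]

\begin{lemma}\label{lm:T}
We have $AT\psi_t\approx TA\psi_t$ for $A=p_j,v_j,Y_j$. For $\tau\in\R$ and
$F\in C_0^\infty(\R\times\R^3)$,
\[
e^{-i\tilde H\tau}T\psi_t\approx T\psi_{t+\tau},\qquad
F(\tilde H,\tilde\Pi)T\psi_t\approx TF(H,\Pi)\psi_t .
\]
\end{lemma}

\begin{proof}
We use \eqref{eq:T1} and \eqref{eq:T2}. The commutators $[\omega,c_l]$ and the
$x$-derivatives of $c_l$ are $O(1/R)$. For $h\in C_0^\infty$, the vector
$(c_l-\delta_{lj})e^{-ik\cdot x_j}h$ and its $x$-derivatives have norm at most
$C/R+C\one(|x|\le2R)$. So $\|(AT-TA)\psi_t\|$ and
$\|(\tilde HT-T(H-V))\psi_t\|$ are bounded by
\[
C\sum_{|\alpha|\le1}\big\|\big(R^{-1}+\one(|x|\le2R)\big)(N+1)^2p^\alpha\psi_t\big\| .
\]
This is $\approx0$ by Lemma \ref{lm:rage} and \eqref{eq:interp}. With
\eqref{eq:Vzero} we obtain $\tilde HT\psi_t\approx TH\psi_t$. Duhamel's formula
and the shift invariance of $\M$ give the statement on the time evolution,
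locally uniformly in $\tau$. The last statement follows by Fourier
transformation of $F$.
\end{proof}

Choose $\theta_0\in C_0^\infty(B)$ equal to one on
$\{E_1\le\Sigma_1\}\times\{E_2\le\Sigma_1\}$, and define
\[
z_t=\theta_0(p)\J^*T\psi_t\in L^2(\R^6)\otimes\F .
\]
The remaining Fock space is the third one, which holds the distant photons.

\begin{lemma}\label{lm:relax}
$T\psi_t\approx\J z_t$.
\end{lemma}

\begin{proof}
Fix $j$. We have $\tilde H\ge H_j-C\lambda$, and the two operators commute. By
Lemma \ref{lm:T} there is therefore $f\in C_0^\infty((-\infty,\Sigma_1))$ with
$f(H_j)T\psi_t\approx T\psi_t$. Let $\Gamma_j=\Gamma(\one(|k|\ge\sigma/2))$ act
on the $j$-th factor. Since $\xi_t$ is supported in $S$,
\[
\|(1-\Gamma_j)T\psi_t\|\le\|\one(|k|<\sigma/2)c_j\xi_t\|\le C/R .
\]
So it suffices to show that $\M[\sprod{T\psi_t}{QT\psi_t}]\to0$ as
$R\to\infty$, where $Q=f(H_j)\Gamma_j(1-J_jJ_j^*)$. The fibers $Q(P)$ vanish
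outside a compact subset of $B_j$, and they depend continuously on $P$. By
Proposition \ref{prop:one} ii), they map into the continuous subspace of
$H_j(P)$.

On the $j$-th factor let
$C_\rho=\Gamma(\one(|y-x_j|\le\rho))\one(\dGamma(\omega)\le\rho)$. In the fibers
this is a compact operator that does not depend on $P$. The function
$n(\rho)=\M[\|\one(|y-x_j|\le\rho)\xi_t\|^2]$ is increasing and bounded. The
photons of the $j$-th factor lie in $|y-x_j|\le R$. Therefore
\begin{equation}\label{eq:tight}
\M\big[\|(1-C_\rho)T\psi_t\|^2\big]\le2\big(\sup n-n(\rho)\big)+C/\rho ,
\end{equation}
which tends to zero as $\rho\to\infty$, uniformly in $R$.

By Lemma \ref{lm:T} and the shift invariance of $\M$, for every $\tau>0$,
\[
\limsup_{R\to\infty}\big|\M[\sprod{T\psi_t}{QC_\rho T\psi_t}]\big|\le
\sup_P\Big\|\frac1\tau\int_0^\tau e^{iH_j(P)s}Q(P)C_\rho\,e^{-iH_j(P)s}\,\rd s\Big\| .
\]
For fixed $P$, the norm on the right tends to zero as $\tau\to\infty$. Indeed,
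if $C_\rho$ is replaced by an operator of rank one, Wiener's theorem gives this
even for the Hilbert--Schmidt norm. The norm is continuous in $P$, and it does
not increase when $\tau$ is doubled. By Dini's theorem, the supremum tends to
zero along $\tau=2^n$. So the left side vanishes, and \eqref{eq:tight} completes
the proof.
\end{proof}

\subsection{The Propagation Observable}\label{sec:obs}

The next proposition says that there are no distant photons and that the two
dressed particles move apart.

\begin{prop}\label{prop:main}
We have $c_3\xi_t\approx0$. If $\theta$ is elementary with direction $u$ and
speed $c$, then
\[
\theta(p)z_t\approx\one(u\cdot x\ge3ct)\,\theta(p)z_t .
\]
\end{prop}

\begin{proof}
We write $w_j=x_j/t$ and $w=y/t$. The symbol $\Op$ denotes Weyl quantization in
the variables $(w,k)$, or in $(w_1,w_2,p)$, with semiclassical parameter $1/t$.

\emph{Step 1. The observable.} Let $L_j$ be the Legendre transform of $E_j$, so
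that $\pi_j=\nabla L_j$ is the inverse of $\nabla E_j$. Let
$\chi\in C^\infty(\R;[0,1])$ vanish on $(-\infty,\beta_2]$ and equal one on
$[\beta_3,\infty)$. Let $C_1=(2C_0+2)/\beta_2$, and let
$\zeta\in C_0^\infty(\R^3;[0,1])$ equal one on $|w|\le C_1$. Define
\begin{align*}
s(w,k)&=\zeta(w)\vartheta(k)\Big(|k|\int_0^{|w|}r\chi(r)\,\rd r-k\cdot w\Big),\\
\Phi_t&=\sum_{j=1,2}\Re\,\zeta(w_j)\big(L_j(w_j)-w_j\cdot p_j\big)+\dGamma(\Op s).
\end{align*}
Put $q(w,k)=-(\hat k-w)\cdot\nabla_ws(w,k)$. For $|w|\le C_1$,
\begin{equation}\label{eq:q}
q=\vartheta(k)\,|k|\,\Big(\big(1-\chi(|w|)\big)(1-\hat k\cdot w)
+\chi(|w|)\,|\hat k-w|^2\Big).
\end{equation}

\emph{Step 2. Its derivative.} Suppose that $|w_1|,|w_2|\le\beta_1$. Near
$w=w_j$ and $k\in S$ we have $s=-k\cdot w$. So, for smooth $h$ supported in $S$,
\[
t\,(\Op s)\,e^{-ik\cdot x_j}h=-e^{-ik\cdot x_j}(k\cdot x_j+b_0)h+O(t^{-\infty}).
\]
In the commutator of $\phi_j(h)$ with $\Phi_t$, the large term $k\cdot x_j$
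cancels against the contribution of $w_j\cdot p_j$. We obtain
\[
t\,i[\phi_j(h),\Phi_t]=\phi_j(ib_0h)+O(t^{-\infty})(N+1)^{1/2},\qquad
t\,i[p_j,\Phi_t]=\pi_j(w_j)-p_j ,
\]
and $t\,i[V,\Phi_t]=x\cdot\nabla V$. Moreover,
$t(\partial_t\Op s+i[\omega,\Op s])=-\Op q+O(1/t)$. For a localized vector
$\ph$, the region where some $|w_j|>\beta_1$ contributes $O(t^{-\infty})$, by
\eqref{eq:cone}. Recalling \eqref{eq:Y}, we conclude that
\[
t\frac{\rd}{\rd t}\sprod{\ph_t}{\Phi_t\ph_t}=-\sprod{\ph_t}{O_t\ph_t}+o(1),
\]
where
\[
O_t=\sum_j\Re\,\zeta(w_j)\big(Y_j-w_j\cdot p_j-\pi_j(w_j)\cdot(v_j-w_j)\big)
+\dGamma(\Op q)-x\cdot\nabla V .
\]
The forms $\Phi_t$ and $O_t$ are bounded on $\Ran\one(H\le\Sigma_2)$, uniformly
in $t\ge1$. Hence $\M[\sprod{\ph_t}{O_t\ph_t}]=0$, and by density
\begin{equation}\label{eq:zero}
\M\big[\sprod{\psi_t}{O_t\psi_t}\big]=0 .
\end{equation}

\emph{Step 3. Evaluation on dressed particles.} The term $x\cdot\nabla V$ does
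not contribute, by \eqref{eq:Vzero}. Since $[\Op q,c_l]=O(1/R)$ uniformly in
$t$,
\[
\sprod{\psi_t}{\dGamma(\Op q)\psi_t}\approx
\sum_{l=1}^3\sprod{c_l\xi_t}{(\Op q)\,c_l\xi_t}.
\]
Let $l=j\in\{1,2\}$. On the support of $c_j$ we have $w=w_j+O(R/t)$, and the
region $|w_j|>\beta_1$ is negligible as $t\to\infty$. By \eqref{eq:q}, we may
therefore replace $\Op q$ in this term by
$\zeta(w_j)\vartheta(k)(|k|-k\cdot w_j)$. Lemma \ref{lm:T} now gives
\[
\sprod{\psi_t}{O_t\psi_t}\approx\sum_{j=1,2}\sprod{T\psi_t}{O_{j,t}T\psi_t}
+\sprod{c_3\xi_t}{(\Op q)\,c_3\xi_t},
\]
where
\[
O_{j,t}=\Re\,\zeta(w_j)\Big(Y_j+\dGamma_j(\vartheta|k|)
-w_j\cdot\big(p_j+\dGamma_j(\vartheta k)\big)-\pi_j(w_j)\cdot(v_j-w_j)\Big).
\]
The vectors $O_{j,t}T\psi_t$ and $O_{j,t}\J z_t$ are uniformly bounded. By Lemma
\ref{lm:relax}, we may thus replace $T\psi_t$ by $\J z_t$. The momenta of $z_t$
lie in a fixed compact subset of $B$, and there smooth functions of $w_j$
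commute with $\J$ up to $O(1/t)$. The other factors in $O_{j,t}$ are translation
invariant. Their expectations in the dressed states are given by Proposition
\ref{prop:one} iv), and $\vartheta=1$ on the photon clouds. Hence
\begin{equation}\label{eq:sum}
\sprod{\psi_t}{O_t\psi_t}\approx\sum_{j=1,2}\sprod{z_t}{(\Op o_j)z_t}
+\sprod{c_3\xi_t}{(\Op q)\,c_3\xi_t},
\end{equation}
where
\[
o_j=\theta_1(p)\,\zeta(w_j)\,\big(p_j-\pi_j(w_j)\big)\cdot
\big(\nabla E_j(p_j)-w_j\big),
\]
and $\theta_1\in C_0^\infty(\R^6;[0,1])$ equals one on $B$. Since $E_j$ is
uniformly convex with bounded Hessian,
\begin{equation}\label{eq:conv}
o_j\ge c'\,\theta_1(p)\,\zeta(w_j)\,|\nabla E_j(p_j)-w_j|^2,\qquad c'>0 .
\end{equation}

\emph{Step 4. Positivity.} Let
\[
r(w,k)=\chi(|w|/C_1)^2+(1-\vartheta(k))^2+\sum_i\chi(n_i\cdot w)^2\vartheta_i(k)^2 .
\]
Then $\sprod{c_3\xi_t}{(\Op r)c_3\xi_t}\approx0$. For the first summand this
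follows from Lemma \ref{lm:far} i), since $|x_j|\le\beta_1t$ up to a negligible
error. For the second it follows from $\vartheta\xi_t=\xi_t$, and for the third
from Lemma \ref{lm:far} ii). In the last two cases we also use
$[c_3,\vartheta_i]=O(1/R)$.

We have $r\ge1$ outside a compact set. On the zero set of $r$ we have
$|w|<C_1$, $\vartheta=1$ and $w\neq\hat k$, so $q>0$ there by \eqref{eq:q}. By
compactness, $q+Cr\ge c''>0$ everywhere if $C$ is large. The sharp G{\aa}rding
inequality \cite{Z} gives
\[
\sprod{c_3\xi_t}{(\Op q)\,c_3\xi_t}\ge c''\|c_3\xi_t\|^2
-C\sprod{c_3\xi_t}{(\Op r)\,c_3\xi_t}-O(1/t),
\]
and it also gives $\Op o_j\ge-O(1/t)$. Now \eqref{eq:zero} and \eqref{eq:sum}
imply
\[
c_3\xi_t\approx0,\qquad\sprod{z_t}{(\Op o_j)z_t}\approx0\quad(j=1,2).
\]

Finally, let $\chi_0\in C^\infty(\R)$ equal one on $(-\infty,3c]$ and vanish on
$[7c/2,\infty)$. On $\supp\theta$ we have $u\cdot\nu\ge4c$. So \eqref{eq:conv}
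shows that
\[
\chi_0\big(u\cdot(w_1-w_2)\big)^2|\theta(p)|^2\le C\sum_j\big(o_j+1-\zeta(w_j)\big).
\]
Moreover, $(1-\zeta(w_j))z_t\to0$ as $t\to\infty$, by \eqref{eq:cone}. Another
application of the G{\aa}rding inequality gives
$\chi_0(u\cdot x/t)\theta(p)z_t\approx0$, which is the second claim.
\end{proof}

\subsection{Asymptotic Completeness}\label{sec:AC}

\begin{proof}[Proof of Theorem \ref{thm:AC}]
Suppose that \eqref{eq:K} fails. By Lemma \ref{lm:sub}, the orthogonal
complement $\K'$ of $\Hdas\oplus\Ran\Oion$ in $\K$ is then non-zero. It is
invariant under $H$ and $\Pi$. Let
\[
\tau(P)=\min\{\eps(p):p_1+p_2=P\}.
\]
By convexity, $\nu(p)=0$ implies $\eps(p)=\tau(p_1+p_2)$. The joint spectral
subspace of $(H,\Pi)$ for the graph of $\tau$ consists of eigenvectors in each
fiber, so it is orthogonal to $\K'$. Hence there are a unit vector $\psi\in\K'$
and a function $F\in C_0^\infty(\{(E,P):E<\Sigma,\ E\ne\tau(P)\})$ such that
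$F(H,\Pi)\psi=\psi$.

Let $f_t\in L^2(\R^6)$ be the vacuum component of $z_t$. The expected number of
photons in the third factor of $T\psi_t$ is $\|c_3\xi_t\|^2\approx0$. By Lemmas
\ref{lm:T} and \ref{lm:relax},
\[
T\psi_t\approx F(\tilde H,\tilde\Pi)T\psi_t\approx
\J\,F(\eps(p),p_1+p_2)f_t\otimes\Omega .
\]
The function $F(\eps(p),p_1+p_2)$ has compact support in $\cO\cap\{\nu\neq0\}$.
So it is a finite sum of elementary functions $\theta_l$. For each $l$, choose
an elementary $\tilde\theta_l$ that equals one on $\supp\theta_l$ and has the
same direction $u_l$ and speed $c_l'$. Put
\[
f_{l,t}=\one(u_l\cdot x\ge3c_l't)\,\theta_l(p)f_t .
\]
By Proposition \ref{prop:main},
$T\psi_t\approx\sum_l\J\tilde\theta_lf_{l,t}\otimes\Omega$. We now apply $T^*$.
On $\Ran\chi_R\otimes\Omega$ it coincides with $I$. Since
$\|\jap x^{-1}f_{l,t}\|=O(1/t)$, the estimate \eqref{eq:clouds} yields
\[
\psi_t=T^*T\psi_t\approx\sum_lJ\tilde\theta_l(p)f_{l,t} .
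\]
But $\sprod{\psi_t}{J\tilde\theta_lf_{l,t}}\to0$ by \eqref{eq:enss}. This
contradicts $\|\psi_t\|=1$, and \eqref{eq:K} is proved.

It remains to show that $\Omega_+$ is onto. As the modes outside $S$ are free,
it suffices to show that $\Ran\Omega_+\supset\H_\Sigma$. Suppose that the
orthogonal complement of $\Ran\Omega_+$ in $\H_\Sigma$ is non-zero, and let
$E_*<\Sigma$ be the infimum of the spectrum of $H$ on it. Choose $0<\eta<\sigma$
with $E_*+2\eta<\Sigma$, and a vector $\ph\ne0$ in this complement with energy
at most $E_*+\eta$. Let $h\in\h_i$ have frequencies in an interval of length
$\eta$. Then $a_+(h)\ph$ has energy at most $E_*+\eta-\sigma<E_*$, so it lies in
$\Ran\Omega_+$. By \eqref{eq:Omega}, $a_+^*(h)a_+(h)\ph$ lies in $\Ran\Omega_+$
as well, because its total energy is at most $E_*+2\eta$. Therefore
\[
\|a_+(h)\ph\|^2=\sprod{\ph}{a_+^*(h)a_+(h)\ph}=0 .
\]
Such functions $h$ span $\h_i$, so $\ph\in\K$. By \eqref{eq:K},
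$\K\subset\Ran\Omega_+$, and we have reached a contradiction.
\end{proof}

\appendix

\section{Operators on Fock Space}\label{app:fock}

We recall some standard formulas; see \cite{DG2} or Appendix A of \cite{FGS4}.
The operator $\Gamma(b)$ acts as $b\otimes\dots\otimes b$ on each $n$-photon
sector. If $b$ is an orthogonal projection, then $1-\Gamma(b)\le\dGamma(1-b)$.
We identify the Fock space over $\h\oplus\dots\oplus\h$ with
$\F\otimes\dots\otimes\F$, and a subscript $l$ indicates the factor on which an
operator acts.

Let $c_1,\dots,c_n$ be self-adjoint operators on $\h$ with $\sum c_l^2=1$. The
second quantization $T$ of the map $h\mapsto(c_1h,\dots,c_nh)$ is an isometry,
and
\begin{gather}
Ta^\sharp(h)=\sum_la_l^\sharp(c_lh)\,T,\label{eq:T1}\\
\Big\|\Big(\sum_l\dGamma_l(b)\,T-T\,\dGamma(b)\Big)\ph\Big\|\le
\sum_l\|[b,c_l]\|\,\|N\ph\| .\label{eq:T2}
\end{gather}
Suppose that the $c_l$ depend on a parameter $x$, with
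$\|\partial_x^\alpha c_l\|\le CR^{-|\alpha|}$. Then Leibniz' rule gives
$\|(\partial_x^\alpha T)\ph\|\le CR^{-|\alpha|}\|N^{|\alpha|}\ph\|$.

The scattering identification $I:\F\otimes\F\to\F$ is the second quantization of
the map $(h_1,h_2)\mapsto h_1+h_2$. Hence $\|I\,2^{-N/2}\|\le1$, and $I$ is
isometric on vectors whose two factors carry photons in disjoint regions. It
satisfies
\begin{equation}\label{eq:I}
\begin{gathered}
a^*(h)I=Ia_1^*(h)=Ia_2^*(h),\qquad a(h)I=I\big(a_1(h)+a_2(h)\big),\\
\dGamma(b)I=I\big(\dGamma_1(b)+\dGamma_2(b)\big).
\end{gathered}
\end{equation}

\section{The Maximal Velocity Estimate}\label{app:mv}

We prove Lemma \ref{lm:basic} iii) by the iteration used in \cite{HSS,APSS}. Let
$s\ge0$; negative $s$ are treated alike. Choose $c\in(\beta,\beta')$, and put
$\delta=1-c/\beta'$. For $0\le r\le s$ and a unit vector $\ph$, let
\[
A_r=\frac{u\cdot x_j-a-cr}d,\qquad
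\ph(r)=e^{-iHr}f(H)\one(u\cdot x_j\le a)\ph .
\]
For real $q\in C_0^\infty((0,\delta))$, let $Q$ be the primitive of $q^2$ that
vanishes on $(-\infty,0]$. Then
\[
\frac{\rd}{\rd r}\sprod{\ph(r)}{Q(A_r)\ph(r)}
=\frac1d\,\sprod{q(A_r)\ph(r)}{(u\cdot v_j-c)\,q(A_r)\ph(r)} .
\]
Take $f_1\in C_0^\infty((-\infty,\Sigma_3))$ with $0\le f_1\le1$ and $f_1f=f$.
Conjugation by $e^{-i\eta u\cdot x_j}$ turns $H$ into
$H+\eta u\cdot v_j+\eta^2/2m_j$. So all iterated commutators of $f(H)$ and
$f_1(H)$ with $x_j$ are bounded from $\H$ to $D(H)$. Let
$\tilde q\in C_0^\infty((0,\delta))$ equal one near $\supp q$. It follows that
\[
\|v_j[q(A_r),f_1(H)]\ph(r)\|\le Cd^{-1}\|\tilde q(A_r)\ph(r)\|+C_nd^{-n},
\]
and that $\sprod{\ph(0)}{Q(A_0)\ph(0)}\le C_nd^{-n}$. By Lemma \ref{lm:basic} i),
$\|v_jf_1(H)q(A_r)\ph(r)\|\le\beta\|q(A_r)\ph(r)\|$. With the notation
$\mathcal I(q)=d^{-1}\int_0^s\|q(A_r)\ph(r)\|^2\,\rd r$, integration gives
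\[
\sprod{\ph(s)}{Q(A_s)\ph(s)}+(c-\beta)\,\mathcal I(q)\le
Cd^{-1}\,\mathcal I(\tilde q)+C_nd^{-n}.
\]
Since $s\le d/\beta'$, every $\mathcal I(q)$ is bounded. Iterating the
inequality $n$ times, we find $\sprod{\ph(s)}{Q(A_s)\ph(s)}\le C_nd^{-n}$. On
the set $\{u\cdot x_j\ge a+d\}$ we have $A_s\ge\delta$, and there $Q(A_s)$ is a
positive constant. This proves the estimate. \qed

\begin{thebibliography}{APSS}

\bibitem[APSS]{APSS} J.~Arbunich, F.~Pusateri, I.~M.~Sigal and A.~Soffer.
Maximal speed of quantum propagation. \emph{Lett. Math. Phys.} 111 (2021).

\bibitem[BKZ]{BKZ} V.~Bach, F.~Klopp and H.~Zenk. Mathematical analysis of the
photoelectric effect. \emph{Adv. Theor. Math. Phys.} 5 (2001).

\bibitem[DG1]{DG1} J.~Derezi\'nski and C.~G\'erard. \emph{Scattering Theory of
Classical and Quantum $N$-Particle Systems}. Springer, 1997.

\bibitem[DG2]{DG2} J.~Derezi\'nski and C.~G\'erard. Asymptotic completeness in
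quantum field theory. Massive Pauli--Fierz Hamiltonians. \emph{Rev. Math. Phys.}
11 (1999).

\bibitem[DGK]{DGK} W.~De Roeck, M.~Griesemer and A.~Kupiainen. Asymptotic
completeness for the massless spin-boson model. \emph{Adv. Math.} 268 (2015).

\bibitem[DM]{DM} W.~Dybalski and J.~S.~M{\o}ller. The translation invariant
massive Nelson model: III. Asymptotic completeness below the two-boson
threshold. \emph{Ann. Henri Poincar\'e} 16 (2015).

\bibitem[Do]{Do} J.~D.~Dollard. Asymptotic convergence and the Coulomb
interaction. \emph{J. Math. Phys.} 5 (1964).

\bibitem[DP1]{DP1} W.~Dybalski and A.~Pizzo. Coulomb scattering in the massless
Nelson model I. Foundations of two-electron scattering. \emph{J. Stat. Phys.}
154 (2014).

\bibitem[DP2]{DP2} W.~Dybalski and A.~Pizzo. Coulomb scattering in the massless
Nelson model IV. Atom-electron scattering. arXiv:1902.08799.

\bibitem[E]{E} V.~Enss. Asymptotic completeness for quantum mechanical potential
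scattering I, II. \emph{Comm. Math. Phys.} 61 (1978); \emph{Ann. Physics} 119
(1979).

\bibitem[F]{F} J.~Fr\"ohlich. Existence of dressed one electron states in a
class of persistent models. \emph{Fortschr. Phys.} 22 (1974).

\bibitem[FGS1]{FGS1} J.~Fr\"ohlich, M.~Griesemer and B.~Schlein. Asymptotic
electromagnetic fields in models of quantum-mechanical matter interacting with
the quantized radiation field. \emph{Adv. Math.} 164 (2001).

\bibitem[FGS2]{FGS2} J.~Fr\"ohlich, M.~Griesemer and B.~Schlein. Asymptotic
completeness for Rayleigh scattering. \emph{Ann. Henri Poincar\'e} 3 (2002).

\bibitem[FGS3]{FGS3} J.~Fr\"ohlich, M.~Griesemer and B.~Schlein. Asymptotic
completeness for Compton scattering. \emph{Comm. Math. Phys.} 252 (2004).

\bibitem[FGS4]{FGS4} J.~Fr\"ohlich, M.~Griesemer and B.~Schlein. Rayleigh
scattering at atoms with dynamical nuclei. \emph{Comm. Math. Phys.} 271 (2007);
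arXiv:math-ph/0509009.

\bibitem[FP]{FP} J.~Fr\"ohlich and A.~Pizzo. Renormalized electron mass in
nonrelativistic QED. \emph{Comm. Math. Phys.} 294 (2010).

\bibitem[FS]{FS} J.~Faupin and I.~M.~Sigal. On Rayleigh scattering in
non-relativistic quantum electrodynamics. \emph{Comm. Math. Phys.} 328 (2014).

\bibitem[Ge]{Ge} C.~G\'erard. On the scattering theory of massless Nelson
models. \emph{Rev. Math. Phys.} 14 (2002).

\bibitem[Gr]{Gr} G.~M.~Graf. Asymptotic completeness for $N$-body short-range
quantum systems: a new proof. \emph{Comm. Math. Phys.} 132 (1990).

\bibitem[GZ]{GZ} M.~Griesemer and H.~Zenk. On the atomic photoeffect in
non-relativistic QED. \emph{Comm. Math. Phys.} 300 (2010).

\bibitem[HSS]{HSS} W.~Hunziker, I.~M.~Sigal and A.~Soffer. Minimal escape
velocities. \emph{Comm. Partial Differential Equations} 24 (1999).

\bibitem[P]{P} A.~Pizzo. One-particle (improper) states in Nelson's massless
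model. \emph{Ann. Henri Poincar\'e} 4 (2003).

\bibitem[Z]{Z} M.~Zworski. \emph{Semiclassical Analysis}. American Mathematical
Society, 2012.

\end{thebibliography}
\end{document}
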